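\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_3}
\newcommand{\gst}{g_{\mathrm{st}}}
\newcommand{\rej}{\mathrm{rej}}

\begin{document}

\title{The topological stable four-genus is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm approximates the topological stable four-genus of knots to within a fixed additive error. It follows that no computable family of lower bounds determines the stable genus, and that the limit defining it converges at no computable rate. The proof encodes the subgroup tests of Bowen, Chapman, Lubotzky and Vidick in algebraically slice knots.
\end{abstract}

\maketitle

\section{Introduction}

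For a knot $K\subset S^3$, let $g_4(K)$ be the least genus of a compact, connected, oriented, locally flat surface in $B^4$ with boundary $K$. Write $NK$ for the connected sum of $N$ copies of $K$. Since $g_4$ is subadditive, we can form the \emph{stable four-genus}
$$\gst(K)=\lim_{N\to\infty}\frac{g_4(NK)}{N}=\inf_{N\geq 1}\frac{g_4(NK)}{N}.$$
This invariant and its smooth counterpart were introduced by Livingston~\cite{Liv}. It satisfies $\gst(kK)=k\,\gst(K)$ for $k\geq 0$, and it defines a seminorm on the rationalized concordance group. All genera in this paper are topological.

Livingston compares the stable genus with stable commutator length, which in free groups can be computed by linear programming~\cite{Cal}. One may ask whether the stable genus can also be computed, at least approximately. We show that it cannot. The following is proved in Section~\ref{sec:Proof}:

\begin{theorem}\label{thm:Main}
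There is an algorithm which takes a Turing machine $M$, and returns a diagram of an algebraically slice knot $K$ and an integer $q$ with the following properties:
\begin{itemize}
\item if $M$ halts, then $\gst(K)\leq q$;
\item if $M$ does not halt, then $\gst(K)\geq q+1$.
\end{itemize}
\end{theorem}

The gap between the two cases can be widened by taking multiples.

\begin{cor}\label{cor:Approx}
Fix $c>0$. No algorithm takes a diagram of a knot $K$ and returns a rational number within $c$ of $\gst(K)$.
\end{cor}

\begin{proof}
Choose an integer $k>2c$. Applied to $kK$, with $K$ as in Theorem~\ref{thm:Main}, such an algorithm would decide whether $M$ halts.
\end{proof}

By the Hahn--Banach theorem, $\gst(K)$ is the largest value taken on $K$ by a real-valued concordance homomorphism which is bounded by $g_4$. One might therefore hope to determine it from a sufficiently rich list of signatures or other computable obstructions. No such list exists:

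\begin{cor}\label{cor:LowerBounds}
Suppose that an algorithm, given a diagram of a knot $K$, enumerates rational lower bounds for $\gst(K)$. Then for each $c>0$ there is a diagram of an algebraically slice knot $K$ for which all of these bounds are at most $\gst(K)-c$.
\end{cor}

The natural upper bounds fare no better:

\begin{cor}\label{cor:Slow}
For each computable function $f\colon\mathbb N\to\mathbb N$, there is an algebraically slice knot $K$, having a diagram with $c$ crossings, such that
$$\frac{g_4(NK)}{N}\geq \gst(K)+1\qquad\text{for all } 1\leq N\leq f(c).$$
\end{cor}

The closest earlier work is that of Livingston~\cite{Liv}, who used Gilmer's genus bound~\cite{Gil} to find knots with $\gst$ close to $1/2$. In his examples, a knot tied into a band of one summand cancels against its mirror image in another summand. Further lower bounds of this kind are due to Iltgen~\cite{Ilt}. On the algorithmic side, undecidability in four-dimensional topology goes back to Markov~\cite{Mar} (see~\cite{DKLR} for a recent application), and computing the four-ball Euler characteristic of a link is NP-hard~\cite{MRST}.

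Our starting point is that a surface bounding $NK$ can choose \emph{which} summands to cancel against each other. Such a choice is a permutation of the summands. We design $K$ so that several permutations have to be chosen, and so that the genus records how well they satisfy a prescribed local test. Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}, building on~\cite{MIP}, proved that the best possible score in such a test cannot be approximated. The main task is to show that every surface of small genus gives rise to permutations with a good score. Gilmer's theorem supplies only a vector space of characters, and we recover the permutations from it by a Fourier argument followed by linear algebra.

Section~\ref{sec:Background} states the results we quote. Section~\ref{sec:Gluings} translates a test into a problem about matching tuples, and compares this problem with a linear relaxation of it. The knots are constructed, and the results above are proved, in Section~\ref{sec:Proof}.

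\medskip
\noindent\textbf{Remarks.}\quad
We do not settle the corresponding question for the smooth stable genus. Our lower bound holds smoothly, but the last step of the upper bound uses Theorem~\ref{thm:CFT}, which rests on Freedman's work. Also, Theorem~\ref{thm:Main} concerns $\gst$ as a function of the knot. We do not claim that any individual value is a non-computable real number.

\section{Background}\label{sec:Background}

\subsection{Subgroup tests}

Let $S$ be a finite set, $W$ a finite subset of the free group $F(S)$, and $\mathcal A$ a collection of subsets of $W$. Let $F(S)$ act on the right on a non-empty finite set $X$. We say that $x\in X$ is \emph{rejected} if
$$\{w\in W \mid xw=x\}\notin\mathcal A,$$
and we write $\rej(X)$ for the proportion of rejected points.

\begin{theorem}[{\cite[Section 7]{BCLV}, \cite{BCV}}]\label{thm:Tests}
There is an algorithm which takes a Turing machine $M$, and returns $(S,W,\mathcal A)$ as above and a rational number $\lambda>0$ with the following properties. If $M$ halts, then $\inf_X\rej(X)=0$. If $M$ does not halt, then $\rej(X)\geq\lambda$ for every $X$.
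\end{theorem}

In~\cite{BCLV}, a test is a probability distribution on finitely many challenges. Each challenge examines the intersection of the stabilizer of a random point with a finite set of words. The sofic value is the supremum, over finite actions, of the probability of passing. The result there is that the test assigned to $M$ has sofic value $1$ if $M$ halts, and at most $1-\lambda$ otherwise. To get the form above, reject a point when it fails some challenge of positive probability. Then $\rej(X)$ lies between the probability of failure and a fixed multiple of it.

We may assume that $\mathcal A$ is non-empty. Otherwise, replace the test by $W=\{1\}$ and $\mathcal A=\{\emptyset\}$, which also rejects every point.

\subsection{Infection and Casson--Gordon signatures}

Let $\eta$ be an unknot in the complement of a link. To \emph{infect} the link along $\eta$ by a knot $J$ is to tie the strands passing through a spanning disk for $\eta$ into $J$, with zero framing.

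Let $\Sigma(K)$ denote the double cover of $S^3$ branched along $K$. A \emph{character} will mean a homomorphism $\chi\colon H_1(\Sigma(K))\to\F$. Let $\sigma(K,\chi)\in\mathbb Q$ be the Casson--Gordon signature $\sigma_1\tau(K,\chi)$ of~\cite{CG}. Put $\zeta=e^{2\pi i/3}$, and write $\sigma_J$ for the Levine--Tristram signature function of $J$.

\begin{theorem}[Gilmer~\cite{Gil}]\label{thm:Gilmer}
Let $K$ be an algebraically slice knot with $H_1(\Sigma(K))\cong(\Z/3)^{2n}$, and let $g=g_4(K)$. Then there is a vector space $Q$ of characters with $\dim Q\geq n-g$, such that $|\sigma(K,\chi)|\leq 4g$ for all $\chi\in Q$.
\end{theorem}

See~\cite[Section 7]{Liv} for this formulation, and~\cite[Section 2]{Mil} for its use in the topological category.

\begin{theorem}[Litherland~\cite{Lit}]\label{thm:Litherland}
The invariant $\sigma(K,\chi)$ is additive under connected sum. Suppose that $K'$ is obtained from $K$ by infection by $J$ along a curve $\eta$ having linking number zero with $K$. Then, under the natural isomorphism $H_1(\Sigma(K'))\cong H_1(\Sigma(K))$,
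$$\sigma(K',\chi)=\sigma(K,\chi)+2\sigma_J\big(\zeta^{\chi(\tilde\eta)}\big),$$
where $\tilde\eta$ is either lift of $\eta$.
\end{theorem}

The two lifts of $\eta$ represent opposite homology classes, and the isomorphism preserves the classes of lifts of curves disjoint from $\eta$. Such an infection also preserves the algebraic concordance class.

\begin{theorem}[Cochran--Friedl--Teichner {\cite[Theorem 1.5]{CFT}}]\label{thm:CFT}
Let $L$ be a link bounding a union $\Delta$ of disjoint slice disks in $B^4$. Let $\eta_1,\dots,\eta_p$ be curves in $S^3-L$ which form a trivial link in $S^3$, and which are null-homotopic in $B^4-\Delta$. Then any link obtained from $L$ by infecting along the $\eta_i$ by knots bounds disjoint locally flat disks in $B^4$.
\end{theorem}

This is the case of their theorem in which the infecting string link is a split union of knotted arcs, so that all its Milnor invariants vanish.

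\section{Gluings and linear models}\label{sec:Gluings}

Throughout this section we fix $(S,W,\mathcal A)$ and $\lambda$ as in Theorem~\ref{thm:Tests}.

\subsection{Removing inequalities}

A test can require that $xw\neq x$. We first express such conditions through equalities, with the help of one generator which acts freely. (A generator without fixed points plays a similar role in~\cite{BCLV}.)

Let $T$ consist of $S$, a letter $z$, and a letter $t_w$ for each $w\in W$. Choose $A\in\mathcal A$, and for each $w\in W-A$ choose distinct $\beta_w,\gamma_w\in\{0,1,2\}$. To these choices associate the set of words
$$\{1\}\cup A\cup\big\{\,t_wz^{-\beta_w},\ \ wt_wz^{-\gamma_w}w^{-1}\ \big|\ w\in W-A\,\big\}\subset F(T).$$
List the resulting sets, repeating words if necessary, as sequences of a common length:
$$(w_{i,1},\dots,w_{i,k}),\qquad 1\leq i\leq m,\qquad w_{i,1}=1.$$
A point $\omega$ of an $F(T)$-set is \emph{certified} if $\omega$, $\omega z$, $\omega z^2$ are distinct, and for some $i$ it is fixed by $w_{i,1},\dots,w_{i,k}$.

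\begin{lemma}\label{lem:Certified}
A certified point is not rejected for the restricted action of $F(S)$. Conversely, for each finite $F(S)$-set $X$, there is an action of $F(T)$ on $\Z/3\times X$ such that $(\alpha,x)z=(\alpha+1,x)$, and $(\alpha,x)$ is certified whenever $x$ is not rejected.
\end{lemma}

\begin{proof}
Let $\omega$ be certified by the sequence associated to $A$, $\beta$, $\gamma$. It is fixed by each word in $A$. If it were fixed by some $w\in W-A$, we would have $\omega z^{\beta_w}=\omega t_w=\omega z^{\gamma_w}$, which is impossible.

For the converse, let $F(S)$ act on the second factor. For each $w\in W$, color the cycles of $w$ to obtain a function $\delta_w\colon X\to\{0,1,2\}$ with $\delta_w(xw)\neq\delta_w(x)$ whenever $xw\neq x$. Put $(\alpha,x)t_w=(\alpha+\delta_w(x),x)$. If $x$ is not rejected, take $A=\{w\in W\mid xw=x\}$, $\beta_w=\delta_w(x)$ and $\gamma_w=\delta_w(xw)$.
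\end{proof}

\subsection{A system of tuples}

Choose $\ell\geq 1$ so that each $w_{i,r}$ has length at most $\ell$. Let $D$ be the set of elements of $F(T)$ of length at most $\ell$, and for $s\in T$ let $D_s=\{w\in D\mid sw\in D\}$.

We define a finite set $V$ of \emph{variables}. For each $\alpha\in\Z/3$, it contains
\begin{itemize}
\item $x_{\alpha,w}$ for $w\in D$;
\item $y_{\alpha,i,r}$ for $1\leq i\leq m$ and $1\leq r\leq k$;
\item the \emph{keys} $\kappa_{\alpha,s}$, $\kappa'_{\alpha,s}$ for $s\in T$, and $\kappa_{\alpha,i}$, $\kappa'_{\alpha,i}$ for $1\leq i\leq m$.
\end{itemize}
The \emph{roots} are the $x_{\alpha,1}$ and the unprimed keys. Let $V_0$ be the set of roots, and $V_1=V-V_0$.

Next we define \emph{tuples} of variables, each with a label in $T\cup\{\circ\}$. The tuples with label $s\in T$ are
$$p_{\alpha,s}=\big(\kappa_{\alpha,s};\ (x_{\alpha,sw})_{w\in D_s}\big),\qquad
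p'_{\alpha,s}=\big(\kappa'_{\alpha,s};\ (x_{\alpha,w})_{w\in D_s}\big),$$
and those with label $\circ$ are
$$p_{\alpha,i}=\big(\kappa_{\alpha,i};\ (x_{\alpha,w_{i,r}})_{1\leq r\leq k}\big),\qquad
p'_{\alpha,i}=\big(\kappa'_{\alpha,i};\ (y_{\alpha,i,r})_{1\leq r\leq k}\big).$$
Unprimed tuples are \emph{positive} and primed tuples are \emph{negative}. Let $m_0$ be the number of positive tuples. For each label we number the positions $0,1,2,\dots$, with the key in position $0$, and we write $p[r]$ for the entry of $p$ in position $r$.

Finally, let $E$ be the following set of formal \emph{equations}:
$$x_{\alpha,z}=x_{\alpha+1,1},\qquad\qquad y_{\alpha,1,r}=x_{\alpha,1}\quad(1\leq r\leq k).$$

The \emph{$N$-fold system} consists of $N$ disjoint copies of the variables, tuples and equations, all with the same set of labels. In it, the index $\alpha$ is replaced by an index $\omega\in\Omega=\Z/3\times\{1,\dots,N\}$.

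\begin{lemma}\label{lem:Forest}
For each label and each position, choose a bijection between the positive and the negative tuples of the $N$-fold system with that label. Join the entries in that position of corresponding tuples by an edge. The resulting graph on the variables is a forest with $|V_1|N$ edges. Each tree contains exactly one root, and its size is bounded by a computable constant independent of $N$. Keys are joined only to keys.
\end{lemma}

\begin{proof}
Give $x_{\omega,w}$ height $|w|$, unprimed keys height $0$, primed keys height $1$, and $y_{\omega,i,r}$ height $\ell+1$. The two ends of an edge have different heights, and no root is an upper end.

Every other variable is the upper end of exactly one edge. This is clear for the primed keys and the $y_{\omega,i,r}$. For $x_{\omega,w}$ with $w\neq 1$, the edge comes from $p_{\omega,s}$ if $w$ begins with $s$, and from $p'_{\omega,s}$ if $w$ begins with $s^{-1}$. Thus descending edges lead from each variable to a unique root. The trees have bounded size because the heights and valences are bounded.
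\end{proof}

\subsection{Gluings}

A \emph{gluing} of degree $N$ is a choice, for each label, of a single bijection between the positive and negative tuples of the $N$-fold system. Using this bijection in every position gives a forest. An equation is \emph{broken} if its two variables lie in different trees.

\begin{prop}\label{prop:Gluing}
An $F(S)$-set $X$ with $N$ points gives a gluing of degree $N$ with at most $|E|\,\rej(X)\,N$ broken equations.
\end{prop}

\begin{proof}
Identify $\Omega$ with the $F(T)$-set $\Z/3\times X$ of Lemma~\ref{lem:Certified}, and match $p_{\omega,s}$ with $p'_{\omega s,s}$. The function $x_{\omega,w}\mapsto\omega w$ is constant along the resulting edges, so $x_{\omega,w}$ lies in the tree of $x_{\omega w,1}$. In particular, the equations of the first kind are unbroken.

For each $\omega$, match the tuples $p_{\omega,i}$ with the tuples $p'_{\omega,i}$ in some order. If $\omega$ is certified by the $i$-th sequence, arrange that $p_{\omega,i}$ is matched with $p'_{\omega,1}$. Then $y_{\omega,1,r}$ lies in the tree of $x_{\omega,1}$ for all $r$. So equations are broken only in copies indexed by rejected points.
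\end{proof}

\subsection{Linear models}

Let $\xi_r$ denote the $r$-th coordinate of a tuple of vectors. The \emph{forms} of a label are the expressions
$$\xi_r\quad(r\geq 0)\qquad\text{and}\qquad \xi_0-\xi_r\quad(r\geq 1),$$
where $r$ runs over the positions for that label. A \emph{linear model} of degree $N$ is an $\F$-vector space $U$ spanned by vectors $a(v)$, one for each variable $v$ of the $N$-fold system, such that:
\begin{enumerate}
\item $a(u)=a(v)$ for each equation $u=v$;
\item for each label and each of its forms $f$, there is a bijection $\theta_f$ from the positive to the negative tuples with that label, with $f(a(\theta_fp))=\pm f(a(p))$ for all $p$.
\end{enumerate}
The bijections for different forms need not agree. We show that they mostly do agree when $U$ has nearly maximal dimension.

\begin{prop}\label{prop:Linear}
One can compute a rational number $0<\epsilon\leq 1$ with the following property. If $\rej(X)\geq\lambda$ for all $F(S)$-sets $X$ with $3N$ points, then every linear model $U$ of degree $N$ satisfies
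$$\dim U\leq(|V_0|-\epsilon)N.$$
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:Forest}, using $\theta_{\xi_r}$ in position $r$, and let $\phi(v)$ be the root of the tree containing $v$. Then $a(v)=\pm a(\phi(v))$, so the vectors of the roots span $U$. Choose a set of roots whose vectors form a basis. This omits
$$\delta=|V_0|N-\dim U$$
roots. Call a variable \emph{bad} if its root is omitted, and call a tuple bad if it has a bad entry. We write $O(\delta)$ for a quantity at most $C\delta$, where $C$ is computable from the system and independent of $N$ and $U$. There are $O(\delta)$ bad variables and tuples.

For each label put $\theta=\theta_{\xi_0}$. A positive tuple $p$ is \emph{faithful} if $\phi(p[r])=\phi((\theta p)[r])$ for all $r$. We claim that all but $O(\delta)$ positive tuples are faithful.

The condition always holds for $r=0$. Fix $r\geq1$, and put $p'=\theta_{\xi_0-\xi_r}(p)$. Apart from $O(\delta)$ choices of $p$, neither $p$ nor $p'$ is bad. In that case, each of the four terms in
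$$a(p[0])-a(p[r])=\pm\big(a(p'[0])-a(p'[r])\big)$$
is a basis vector up to sign. The terms in position $0$ come from roots which are keys, and those in position $r$ come from roots which are not. Hence
$$\phi(p'[0])=p[0]\qquad\text{and}\qquad\phi(p'[r])=\phi(p[r]).$$
But $\phi(p'[0])$ is the key of $\theta^{-1}p'$, and distinct positive tuples have distinct keys. So $p'=\theta p$, and the claim follows.

Now let $F(T)$ act on $\Omega$ by the rule $\theta(p_{\omega,s})=p'_{\omega s,s}$. Call $\omega$ \emph{exceptional} if one of the tuples $p_{\omega,s}$ or $\theta^{-1}(p'_{\omega,1})$ is not faithful, or if one of the equations indexed by $\omega$ involves a bad variable. There are $O(\delta)$ exceptional points.

Let $w\in D$. If there is no exceptional point within distance $|w|$ of $\omega$ in the Schreier graph, then
\begin{equation}\label{eq:Words}
\phi(x_{\omega,w})=x_{\omega w,1}.
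\end{equation}
This follows by induction on $|w|$. If $w=su$ in reduced form, then faithfulness of $p_{\omega,s}$ gives $\phi(x_{\omega,w})=\phi(x_{\omega s,u})$. If $w=s^{-1}u$, then faithfulness of $p_{\omega s^{-1},s}$ gives $\phi(x_{\omega,w})=\phi(x_{\omega s^{-1},u})$.

Suppose that no exceptional point lies within distance $\ell+1$ of $\omega=(\alpha,\nu)$. This excludes $O(\delta)$ points. If neither variable of an equation is bad, then they have the same root. So Equation~\eqref{eq:Words} and the equations of the first kind give $\omega z=(\alpha+1,\nu)$ and $\omega z^2=(\alpha+2,\nu)$.

Write $\theta^{-1}(p'_{\omega,1})=p_{\omega',i}$. Since this tuple is faithful, the equations of the second kind give
$$\phi(x_{\omega',w_{i,r}})=\phi(y_{\omega,1,r})=x_{\omega,1}\qquad(1\leq r\leq k).$$
Taking $r=1$ shows that $\omega'=\omega$. Equation~\eqref{eq:Words} then shows that each $w_{i,r}$ fixes $\omega$. Thus $\omega$ is certified.

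By Lemma~\ref{lem:Certified}, the $F(S)$-set $\Omega$ has at most $C\delta$ rejected points, for a computable integer $C\geq1$. So $C\delta\geq 3N\lambda$, and we can take $\epsilon=\min(1,3\lambda/C)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main}}\label{sec:Proof}

We keep the notation of Section~\ref{sec:Gluings}, and set
\begin{equation}\label{eq:Constants}
d=\lceil (m_0+2)/\epsilon\rceil,\qquad n=d\,|V|,\qquad q=d\,|V_1|+m_0.
\end{equation}
The knot will contain $d$ parallel \emph{layers} of the system. Our surfaces have an extra cost $m_0$ per summand which the lower bound does not detect. This cost is shared by all the layers, while the loss $\epsilon$ of Proposition~\ref{prop:Linear} occurs in each layer.

\subsection{Construction of the knot}

Let $R$ be the square knot. It is obtained from the two-component unlink by attaching one band, and $H_1(\Sigma(R))\cong(\Z/3)^2$. Thus $nR$ is obtained from an oriented unlink $L$ with $n+1$ components by attaching $n$ bands. Index the components of $L$ by $*$ and by the pairs $(v,j)$, with $v\in V$ and $1\leq j\leq d$. The group $\pi_1(S^3-L)$ is free on based meridians $\mu_*$ and $\mu_{v,j}$.

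A \emph{box} is a positively parametrized cube $[0,1]^3\subset S^3$ which meets $L$ in a row of strands $\{\frac12\}\times\{h_i\}\times[0,1]$, all oriented upwards. Its \emph{front face} is $\{0\}\times[0,1]^2$. A box comes with a path in $S^3-L$ from the base point to the center of the front face. Continuing this path by straight segments determines a based meridian for each strand.

Any finite list of our generators, with repetitions allowed, is the list of meridians of some box. Indeed, take a regular neighborhood of a tree whose branches run to $L$ along the tails of the given meridians. By general position, we can choose finitely many such boxes disjoint from each other and from the bands. We choose
\begin{itemize}
\item for each tuple $p$, a box with meridians $\mu_*$ and $\mu_{p[r],j}$, for all positions $r$ and layers $j$, in an order depending only on the label;
\item for each equation $u=v$ and each layer $j$, a box with meridians $\mu_{u,j}$ and $\mu_{v,j}$.
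\end{itemize}

We now choose \emph{test curves} in the complement of $L$ and the bands. Each is an unknot, and they lie in disjoint balls.
\begin{enumerate}
\item Around each band, take a small linking circle, called a \emph{band curve}.
\item In each equation box, take an \emph{equation curve}, freely homotopic to $\mu_{u,j}\mu_{v,j}^{-1}$.
\item In the box of a positive tuple $p$, take one curve for each form and each layer $j$. It is freely homotopic to $\mu_{p[r],j}\mu_*^{-1}$ for the form $\xi_r$, and to $\mu_{p[0],j}\mu_{p[r],j}^{-1}$ for the form $\xi_0-\xi_r$. Use the same curves in the cube for all positive tuples with a given label.
\item In the box of a negative tuple, take the reflections, in the horizontal midplane of the cube, of the curves used for the positive tuples with that label.
\end{enumerate}
The curves in (4) are \emph{negative}, and all others are \emph{positive}. Up to inversion, the homotopy classes of the curves in (4) are given by the formulas in (3). Every test curve has linking number zero with $nR$.

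Band curves and equation curves have \emph{type} $1$. The type of any other test curve is its triple (label, form, layer), and we number these types $2,\dots,h$. Let $P$ be the number of test curves. Fix, once and for all, a positive integer $c_0$ which bounds $|\sigma(R,\chi)|$ for the nine characters of $R$. Put
$$b=2P,\qquad H=12(4+c_0)\,nPb^h.$$
Let $J$ be the trefoil with $\sigma_J(\zeta^{\pm1})=2$. We define $K$ by infecting $nR$ along each positive test curve of type $\tau$ by the connected sum of $Hb^\tau$ copies of $J$, and along each negative one by the mirror image of that sum.

A diagram for $K$ can be computed from $M$. The knot is algebraically slice, and $H_1(\Sigma(K))\cong(\Z/3)^{2n}$.

Concretely, $K$ is obtained from $nR$ by tying knots in the bands and inserting a string link in each box. For a given label, all positive boxes receive the same string link $\Lambda$. The negative boxes receive its reflection $\Lambda^{-1}$, which is its inverse up to concordance.

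\subsection{The upper bound}

The cancellation of a string link against its inverse used below is a familiar device; compare~\cite{Liv,CD,JKP}.

\begin{prop}\label{prop:Upper}
There is a constant $C_K$ such that a gluing of degree $N$ with $e$ broken equations gives
$$g_4(NK)\leq qN+C_Ke.$$
\end{prop}

\begin{proof}
Form the connected sum $NK$ along the components $*$, away from the boxes and bands. Then $NK$ is obtained from an unlink $L_N$ with $nN+1$ components by inserting string links in the boxes and attaching $nN$ knotted bands. Join the base points of the summands to a common base point. This gives a based meridian $\mu_{v,j}$ for each variable $v$ of the $N$-fold system and each layer $j$. We construct a surface in four steps.

\emph{Step 1.} Cut the $nN$ bands by saddle moves. This leaves $L_N$, with the string links inserted.

\emph{Step 2.} For each pair of tuples matched by the gluing, join the front faces of their boxes by a three-dimensional one-handle. Choose these handles disjoint from $L_N$, from the other boxes and from each other. Choose the core of each to be homotopic in $S^3-L_N$, relative to its endpoints, to the path which runs through the base point along the paths of the two boxes.

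We can parametrize the union of two boxes and their handle so that the boxes face each other, with one turned upside down by a rotation about an axis parallel to its row of strands. Corresponding strands are then opposite one another, with opposite orientations. Slide both string links into the top third of this ball. At the middle height, join each pair of corresponding strands by a flat band, and perform the saddle moves along these bands.

Above the bands, the strands now pass successively through $\Lambda$ and $\Lambda^{-1}$, in one order or the other. Remove this product by a concordance. Then undo the saddle move between the two strands of the component $*$, by a further saddle move.

There are $m_0N$ matched pairs. The bands which remain correspond to the edges of $d$ copies of the forest of the gluing. So this step uses $d|V_1|N+2m_0N$ saddles.

\emph{Step 3.} For each broken equation, change crossings in its $d$ boxes to make their string links trivial. This takes at most $2C_Ke$ saddles in all, where $C_K$ depends only on the construction of $K$.

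\emph{Step 4.} Let $L'$ be the link obtained from $L_N$ by attaching the bands which remain from Step 2. Our current link is obtained from $L'$ by infection along the equation curves of the unbroken equations.

The bands form a forest on the components of $L_N$. Hence $L'$ has $nN+1-d|V_1|N$ components, and it bounds the evident ribbon disks $\Delta$. The group $\pi_1(B^4-\Delta)$ is the quotient of $\pi_1(S^3-L_N)$ by one relation for each band. By our choice of the handles, the band corresponding to an edge from $u$ to $v$ in layer $j$ gives the relation $\mu_{u,j}=\mu_{v,j}$. The equation curves of unbroken equations are therefore null-homotopic in $B^4-\Delta$. They form a trivial link in $S^3$. By Theorem~\ref{thm:CFT}, our current link bounds disjoint locally flat disks, and we cap it off with these.

The resulting surface is oriented and connected. Its Euler characteristic is at least
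$$\big(nN+1-d|V_1|N\big)-nN-\big(d|V_1|N+2m_0N\big)-2C_Ke=1-2qN-2C_Ke.$$
This gives the stated bound.
\end{proof}

\subsection{A Fourier lemma}

The signatures of $NK$ are sums with both positive and negative terms. The following lemma controls cancellation in such sums. Its proof is an instance of the classical method of Riesz products.

\begin{lemma}\label{lem:Fourier}
Let $Q$ be a finite-dimensional $\F$-vector space. Let $u_1,\dots,u_p\in Q^*$ be non-zero and pairwise non-proportional, and let $c_1,\dots,c_p$ be non-zero integers. Define
$$f(\chi)=\sum_{\{i\,\mid\,u_i(\chi)\neq0\}}c_i .$$
Then for $0<s\leq\frac12$, the dimension $\rho$ of the span of the $u_i$ satisfies
$$\rho\leq s\sum_i|c_i|+\frac3s\max_{\chi\in Q}|f(\chi)|.$$
\end{lemma}

\begin{proof}
Reorder so that $u_1,\dots,u_\rho$ is a basis for the span, and put $s_j=s\,\mathrm{sign}(c_j)$ for $j\leq\rho$. Choose $\chi$ at random so that $u_1(\chi),\dots,u_\rho(\chi)$ are independent, and $u_j(\chi)$ takes each of the values $\pm1$ with probability $(1-s_j)/3$.

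The expectation of $\zeta^{\pm u_j(\chi)}$ is $s_j$. So the expectation of $\zeta^{u_i(\chi)}$ is the product of the $s_j$ over those basis vectors $u_j$ which occur in $u_i$. For $i>\rho$ this product has at least two factors, and hence absolute value at most $s^2$.

We have
$$f(\chi)=\tfrac23\sum_ic_i\big(1-\mathrm{Re}\,\zeta^{u_i(\chi)}\big),$$
and the uniform average of $f$ is $\frac23\sum_i c_i$. This exceeds the expectation of $f$ by at least $\frac23\big(s\rho-s^2\sum_i|c_i|\big)$. The difference of the two averages is at most $2\max|f|$, and the lemma follows.
\end{proof}

\subsection{The lower bound}

We first express the values of a character on the test curves in terms of the variables. For each $(v,j)$, choose a based loop which misses $L$ and the bands, and which represents $\mu_{v,j}\mu_*^{-1}$ in $\pi_1(S^3-L)$. Lift these loops to $\Sigma(nR)$, starting at a fixed preimage of the base point. Let $a_j(v)$ be the linear functional on characters given by evaluation on the corresponding lift.

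\begin{lemma}\label{lem:Colors}
Consider the space of characters of $nR$ which vanish on the lifts of all band curves. The functionals $a_j(v)$ span its dual. On this space, evaluation on a lift of a test curve equals, up to sign,
\begin{itemize}
\item $a_j(v)$, if the curve is freely homotopic in $S^3-L$ to $(\mu_{v,j}\mu_*^{-1})^{\pm1}$;
\item $a_j(u)-a_j(v)$, if it is freely homotopic to $(\mu_{u,j}\mu_{v,j}^{-1})^{\pm1}$.
\end{itemize}
\end{lemma}

\begin{proof}
A character $\chi$ corresponds to a dihedral representation of $\pi_1(S^3-nR)$, acting on $\F$ by affine maps. Meridians act by reflections. A loop $\gamma$ with even linking number acts by translation by $\chi(\tilde\gamma)$.

Let $Y$ be the complement of $L$ and the bands. The group $\pi_1(Y)$ surjects onto both $\pi_1(S^3-nR)$ and $\pi_1(S^3-L)$, and the kernel of the second map is normally generated by the band curves. So for the characters under consideration, the representation of $\pi_1(Y)$ factors through the free group $\pi_1(S^3-L)$. There $\mu_{v,j}\mu_*^{-1}$ acts by translation by $a_j(v)(\chi)$.

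This gives the formulas, since conjugation changes a translation only by a sign which is independent of $\chi$. If all the $a_j(v)$ vanish on $\chi$, then all the generators act by the same reflection, and so $\chi=0$.
\end{proof}

\begin{prop}\label{prop:Lower}
If $\rej(X)\geq\lambda$ for all $F(S)$-sets $X$ with $3N$ points, then
$$g_4(NK)\geq(q+1)N.$$
\end{prop}

\begin{proof}
Let $g=g_4(NK)$. By~\eqref{eq:Constants}, we have $q+1\leq d|V_1|+d\epsilon\leq n$. So we may assume that $g\leq nN$. Let $Q$ be the space of characters of $NK$ given by Theorem~\ref{thm:Gilmer}, so that $\dim Q\geq nN-g$.

Each of the $PN$ test curves $\eta$ of $NK$ determines a functional $u_\eta\in Q^*$, up to sign, by evaluation on a lift. For a non-zero class $\pm u$ in $Q^*$ and a type $\tau$, let $e_\tau(u)$ be the number of positive curves of type $\tau$ with $u_\eta=\pm u$, minus the number of such negative curves. Put
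$$c(u)=\sum_{\tau=1}^hb^\tau e_\tau(u),\qquad
f(\chi)=\sum_{\{\pm u\,\mid\,u(\chi)\neq0\}}c(u).$$
By Theorem~\ref{thm:Litherland},
$$\sigma(NK,\chi)=\sigma(nNR,\chi)+4Hf(\chi).$$
For $\chi\in Q$, the left side is at most $4nN$ in absolute value, and the first term on the right is at most $c_0nN$. Hence
$$\max_Q|f|\leq\frac{(4+c_0)nN}{4H}=\frac{N}{48Pb^h},\qquad\text{while}\qquad \sum_{\pm u}|c(u)|\leq Pb^hN.$$
Apply Lemma~\ref{lem:Fourier} with $s=1/(4Pb^h)$. It shows that the functionals $u$ with $c(u)\neq0$ span a space of dimension at most $N/4+N/4$.

Call a non-zero class $\pm u$ \emph{heavy} if it equals $\pm u_\eta$ for at least $b$ test curves $\eta$. There are at most $PN/b=N/2$ heavy classes. Let $Z\subset Q^*$ be spanned by the heavy classes and by those with $c(u)\neq0$. Then $\dim Z\leq N$.

If $u\notin Z$, then $\sum_\tau b^\tau e_\tau(u)=0$, and $|e_\tau(u)|<b$ for every $\tau$. It follows that $e_\tau(u)=0$ for every $\tau$, since the first non-zero one would be divisible by $b$.

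Now pass to $U=Q^*/Z$, which is the dual of the annihilator $Q'\subset Q$ of $Z$. We have
\begin{equation}\label{eq:DimBelow}
\dim U\geq nN-g-N.
\end{equation}
Every preimage of a non-zero element of $U$ lies outside $Z$. So for each type, each non-zero class in $U/{\pm1}$ is represented by equally many positive and negative curves of that type. This has two consequences.
\begin{itemize}
\item All curves of type $1$ are positive, so they all represent zero in $U$.
\item For each other type, the total numbers of positive and negative curves agree. So there is a bijection between them which preserves their classes in $U/{\pm1}$.
\end{itemize}

In particular, the characters in $Q'$ vanish on the lifts of all band curves. We can therefore apply Lemma~\ref{lem:Colors} in each of the $N$ summands. It gives vectors $a_j(v)$ which span $U$, indexed by the layers $j$ and the variables $v$ of the $N$-fold system. It also identifies the two consequences above with conditions (1) and (2) in the definition of a linear model.

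Thus, for each $j$, the vectors $a_j(v)$ span a linear model $U_j$ of degree $N$. By Proposition~\ref{prop:Linear},
$$\dim U\leq\sum_{j=1}^d\dim U_j\leq d(|V_0|-\epsilon)N.$$
Combining this with~\eqref{eq:DimBelow} and~\eqref{eq:Constants}, we obtain
$$g\geq\big(d|V_1|+d\epsilon-1\big)N\geq\big(d|V_1|+m_0+1\big)N=(q+1)N.\qedhere$$
\end{proof}

\subsection{Completion of the proof, and corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Given $M$, compute $(S,W,\mathcal A)$ and $\lambda$ as in Theorem~\ref{thm:Tests}, and then $K$ and $q$ as above. For any $F(S)$-set $X$ with $N$ points, Propositions~\ref{prop:Gluing} and~\ref{prop:Upper} give
$$\gst(K)\leq\frac{g_4(NK)}{N}\leq q+C_K|E|\,\rej(X).$$
If $M$ halts, the last term can be made arbitrarily small, so $\gst(K)\leq q$. If $M$ does not halt, then Proposition~\ref{prop:Lower} applies for every $N$, so $\gst(K)\geq q+1$.
\end{proof}

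\begin{proof}[Proof of Corollary~\ref{cor:LowerBounds}]
Suppose that the conclusion fails for some $c$, and choose an integer $k\geq c$. Given $M$, compute $K$ and $q$, and enumerate the lower bounds for $kK$. If $M$ halts, they are all at most $kq$. If $M$ does not halt, one of them exceeds $k(q+1)-c\geq kq$. The machines which do not halt would thus form a recursively enumerable set, which they do not.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Slow}]
Given $M$, let $c$ be the number of crossings in the computed diagram of $K$. By a finite search, we can decide whether there is an $F(S)$-set $X$ with $3N$ points, for some $N\leq f(c)$, such that $\rej(X)<\lambda$. If there is one, then $M$ halts.

Since the halting problem is undecidable, there is a halting machine for which no such $X$ exists. Its knot has $\gst(K)\leq q$ by Theorem~\ref{thm:Main}. On the other hand, Proposition~\ref{prop:Lower} gives $g_4(NK)\geq(q+1)N$ for all $N\leq f(c)$.
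\end{proof}

\end{document}
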